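\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Cor}[Lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{{\sf E}}
\newcommand{\R}{\mathbb R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title[Long wave limits over random topography]
{The KdV and KdV--Burgers limits of water waves over random topography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional gravity waves of amplitude $\ep^2$ and wavelength
$\ep^{-1}$ over a bottom $y=-1+\ep^p\beta(x)$, where $\beta$ is a stationary
mixing process and $0<p\le1$. For waves generated from rest, we prove that with
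probability tending to one the full Euler equations, without surface tension,
have a solution on the long time scale. This solution is uniformly approximated
by deterministic profiles read in random characteristic coordinates. The profiles
obey the KdV equation for $p>1/2$, the KdV--Burgers equation for $p=1/2$, and the
heat equation for $p<1/2$.

The case $p=1$ was treated by de Bouard, Craig, D\'{\i}az-Espinosa, Guyenne and
Sulem through a consistency analysis. The convergence theorem corrects both of
the effective constants found there. The case $p=1/2$ is the rougher regime
which that work left open.
\end{abstract}
\maketitle

\section{Introduction}

A long wave which crosses an irregular sea bed is delayed by it and scattered by
it. In the KdV regime these effects accumulate over so many wavelengths that they
can compete with dispersion and nonlinearity. De Bouard, Craig,
D\'{\i}az-Espinosa, Guyenne \& Sulem \cite{dB} considered waves of amplitude
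$\ep^2$ and length $\ep^{-1}$ over a stationary mixing bottom of amplitude $\ep$,
which varies on the scale of the depth. Their main result, Theorem 5.7, is a
consistency statement for a truncated Hamiltonian. It gives a KdV equation with a
speed correction $a_{KdV}$ and an extra linear term $br$, where $b$ is
proportional to $\E(\beta_x^3)$. Solutions of the Euler equations are not
estimated there, and bottoms of amplitude $\sqrt\ep$ are left for later study.

In this paper we prove convergence for the Euler equations themselves, for
bottoms of amplitude $\ep^p$ with any $0<p\le1$. The only mixing assumption is the
integrability of the mixing rate, which is also assumed in \cite{dB}. For every
$T$, the solution exists up to time $T/\kappa$, where
$\kappa=\max(\ep^3,\ep^{2+2p})$, and
\[
 \eta(x,t)=\ep^2\sum_\pm q_\pm\big(\kappa t,\ep(\pm z(x)-t)\big)+o(\ep^2)
\]
uniformly in $x$ and $t$, in probability (Theorem \ref{main}). Here $z$ is a
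random travel time and the $q_\pm$ are deterministic. In the critical case
$p=1/2$ they solve
\[
 q_\tau+\tfrac32qq_Y+\tfrac16q_{YYY}=\tfrac18\sigma^2q_{YY},
 \qquad \sigma^2=\int_\R\E\big(\beta(0)\beta(y)\big)\,dy,
\]
and the fluctuation of $\ep z$ is a Brownian motion. For $p>1/2$ the right side
is absent, and for $p<1/2$ the KdV terms are. When $p=1$ it follows that $b=0$
for all statistics, and that the speed correction is
$\frac12\E(\beta D\coth D\,\beta)$. The waves are generated from rest by a smooth
source, so they are well prepared. We do not treat arbitrary Cauchy data.

There are two main difficulties. For $p\le1/2$ the scattered wave carries a fixed
fraction of the energy, so it cannot be treated as a small remainder in $L^2$.
We prove that it is small in $L^\infty$, because distinct frequencies decorrelate.
Secondly, the velocity gradient has size $\ep^{2+p}$, so the usual energy
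estimates allow exponential growth well before the KdV time. We construct instead
a wave action for the linearized equations, which changes at the rate $\ep^3$.
All Sobolev norms then grow at most like powers of $1/\ep$, and a Nash--Moser
iteration absorbs this loss.

Long wave equations over rough bottoms go back to Hamilton (1977) \cite{Ha}, whose
conformal coordinates we use, and to Rosales \& Papanicolaou (1983) \cite{RP}.
Hamiltonian derivations are given by Craig, Guyenne, Nicholls \& Sulem (2005)
\cite{CGNS} and Craig, Guyenne \& Sulem (2009) \cite{CGS}. For linear waves, the
deterministic spreading and random delay of a front is the theory of O'Doherty \&
Anstey (1971) \cite{OA}. It is developed in Clouet \& Fouque (1994) \cite{CF},
Nachbin \& S\o lna (2003) \cite{NS} and the book \cite{FGPS}, whose transfer
matrix method we follow. The dissipative KdV equation is not new. Equations of
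this type were derived from Boussinesq models by Mei \& Li (2004) \cite{ML} and by
Garnier, Mu\~noz Grajales \& Nachbin (2007) \cite{GMN}, the latter being closest
to our critical regime. The conservation of wave action is a principle due to
Bretherton \& Garrett (1968) \cite{BG}.

Rigorous KdV limits for flat or slowly varying bottoms are found in Craig (1985)
\cite{Cr}, Schneider \& Wayne (2000) \cite{SW}, Alvarez-Samaniego \& Lannes (2008)
\cite{AL} and Chazel \cite{Ch}. M\'esognon-Gireau \cite{MG} obtains long existence
times over large topography, with surface tension, by differentiating in time. We
use that device in Section 4. For large-time existence of gravity waves see also
Fradin \& Melinand (2026) \cite{FM}. For rapidly varying bottoms, Craig, Lannes \&
Sulem (2012) \cite{CLS} and Gloria \& Lee (2026) \cite{GL} prove consistency in a
shallow water regime different from ours, and convergence is open there.
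McGinnis \& Wright (2023) \cite{MW} justify the KdV equation for random FPUT
lattices, under a transparency condition which forces the analogue of $\sigma$ to
vanish. We have found no earlier convergence theorem on the KdV time scale for
water waves over a stationary random bottom.

Section 2 sets out the equations and the properties of the Dirichlet--Neumann
operator. Section 3 contains all of the probability, and treats linear waves. In
Section 4 a Boussinesq system is used to build approximate solutions of any order.
Section 5 proves their stability and the main theorem. Section 6 compares the
result with \cite{dB} and discusses ensemble averages.

\section{Hamiltonian formulation}

\subsection{Hamilton equations}
Gravity and the mean depth are set to $1$. The fluid occupies the region
$-1+\delta\beta(x)<y<\eta(x,t)$. Our hypothesis on the bottom is the following.

\smallskip\noindent
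(H) {\it The process $\beta$ is stationary, has mean zero, and is bounded in
$W^{1,\infty}(\R)$ by a deterministic constant. It is strongly mixing, with a
nonincreasing rate $\alpha$ such that $\int_0^\infty\alpha<\infty$.}
\smallskip

Let $\psi$ be the surface value of the velocity potential and $G=G(\eta)$ the
Dirichlet--Neumann operator. The Hamiltonian is $\frac12\int(\psi G\psi+\eta^2)$.
With a mass source $S$ and a surface pressure $P$, the equations are
\begin{equation}\label{ww}
 \eta_t-G(\eta)\psi=S,\qquad \psi_t+\eta+\mathcal N=-P,
\end{equation}
where
\[
 \mathcal N=\tfrac12\psi_x^2-\tfrac12(1+\eta_x^2)B^2,\qquad
 B=\frac{G\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x .
\]
We use the shape derivative formula (\cite{La}, and \cite{ABZ} for general
bottoms)
\begin{equation}\label{shape}
 dG(\eta)[\dot\eta]\psi=-G(\eta)(B\dot\eta)-\partial_x(V\dot\eta).
\end{equation}

Throughout, $\ep$ and $\delta$ are small, and constants $C$ are deterministic and
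independent of them. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer
to $L^2(dx)$. We set $D=-i\partial$ and $|\theta|_r=\|\theta_x\|_{H^{r-1}}$.

\subsection{Description of $G(\eta)$}
Let $\Theta$ be the bounded harmonic function in the fluid at rest which equals
$0$ on the surface and $-1$ on the bottom. With a conjugate function $\xi$, the
map $\xi+i\Theta$ is conformal onto the flat strip. Put
\[
 \mu(x)=\partial_y\Theta(x,0)=\partial_x\xi(x,0).
\]
The maximum principle gives $|\Theta-y|\le C\delta$. By odd reflection in the
surface and interior estimates, all derivatives of $\Theta-y$ are $O(\delta)$ for
$y\ge-1/2$. Hence $\mu=1+O(\delta)$ in every $W^{r,\infty}$, and Sobolev norms in
$x$ and in $\xi$ are uniformly equivalent.

Conformal invariance gives $G(0)=\mu D_\xi\tanh D_\xi=-\partial_x\cQ_0\partial_x$,
where
\begin{equation}\label{Q0}
 \cQ_0^{-1}f=\mu f-\partial_xK(\mu^{-1}f_x),\qquad
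 K=\frac{D_\xi\coth D_\xi-1}{D_\xi^2}=\sum_{j\ge1}\frac{2}{D_\xi^2+j^2\pi^2}.
\end{equation}
The operator $K$ has order $-1$ and a positive kernel of mass $1/3$. With
$K'=K\mu^{-1}-\frac13$, it follows that
\begin{equation}\label{near}
 \|(\cQ_0^{-1}-1)f\|_{H^r}+\|K'f\|_{H^r}\le C\big(\delta\|f\|_{H^r}+\|f_x\|_{H^r}\big).
\end{equation}

We say that an operator $A$ has \emph{order one with bound $M$} if
$\|A\theta\|_{H^r}\le M|\theta|_{r+1}$ for $|r|\le1$. Let $\cD=\mu\partial_x$.

\begin{Lemma}\label{DN}
{\rm(i)} One has $G(\eta)=-\partial_x\cQ(\eta)\partial_x$. For each integer
$r_0\ge2$, the map $\cQ$ is analytic, with uniform bounds, from a small ball of
$W^{r_0+1,\infty}$ to the isomorphisms $H^r\to H^{r+1}$, $|r+\frac12|\le r_0$.

{\rm(ii)} Let $\eta$ be small in $W^{5,\infty}$ and $X_i=W_i\partial_x$. Then
$[X_1,G]$, $[X_1,[X_2,G]]$ and $[X_1,dG[\dot\eta]]$ have order one. Their bounds
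are $C$ times the product of the $W^{5,\infty}$ norms of those of
$W_1,W_2,\dot\eta$ which occur.

{\rm(iii)} If $\eta$ is small in $W^{3,\infty}$, the iterated commutator
${\rm ad}_{\cD}^iG$ has order one with bound $C_i(1+\|\eta\|_{W^{i+3,\infty}})$.
\end{Lemma}

\begin{proof}
Compose the inverse conformal map with $(x,y)\mapsto(x,y+\chi(y)\eta(x))$, where
$\chi$ is smooth, $\chi(0)=1$ and $\chi=0$ for $y\le-1/2$. The Dirichlet integral
becomes $\int(I+\mathbf C)\nabla\phi\cdot\nabla\phi$ on the flat strip. The
symmetric matrix $\mathbf C$ is a pointwise analytic function of $(\eta,\eta_x)$
which vanishes at zero. It is supported where the conformal map is smooth.

Let $\mathcal H\psi$ be the gradient of the harmonic extension of $\psi$ to the
flat strip, with Neumann condition at the bottom. Let $\Pi$ be the orthogonal
projection onto gradients of functions vanishing at the top. The variational
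problem gives $\nabla\phi=(I+\Pi\mathbf C)^{-1}\mathcal H\psi$, and so
\[
 G=\mu G_{\mathbf C},\qquad
 G_{\mathbf C}=\mathcal H^*\mathcal H+\mathcal H^*\mathbf C(I+\Pi\mathbf C)^{-1}\mathcal H .
\]
Here $\mathcal H=\mathcal H_0\partial_\xi$, where $\mathcal H_0$ maps $H^r$ to
$H^{r+1/2}_\xi L^2_\Theta$. On the latter space $\Pi$ has norm one, and
multiplication by $\mathbf C$ is controlled by
$\sup_\Theta\|\mathbf C\|_{W_\xi^{r_0,\infty}}$. The Neumann series proves (i).

Now let $X=W(\xi)\partial_\xi$. Transporting the Dirichlet integral by the flow of
$X$ gives
\[
 [G_{\mathbf C},X]=W_\xi G_{\mathbf C}+dG_{\mathbf C}[\mathbf C'],\qquad
 \mathbf C'=-W\mathbf C_\xi+W_\xi\,{\rm diag}(1+\mathbf C_{11},-1-\mathbf C_{22}).
\]
This identity may be differentiated in $\mathbf C$. Thus commuting $X$ with an
operator $d^jG_{\mathbf C}[\mathbf C_1,\dots,\mathbf C_j]$ produces operators of
the same form, with at most one more derivative on one matrix. Each has order one
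with bound $C\prod_i\sup_\Theta\|\mathbf C_i\|_{W_\xi^{2,\infty}}$. This proves
(ii), and (iii) follows by the Landau--Kolmogorov inequality.
\end{proof}

In particular $\langle\theta,G\theta\rangle\simeq|\theta|_{1/2}^2$. From (iii),
Leibniz' rule and interpolation we obtain the tame bound
\begin{equation}\label{tameG}
 \|G(\eta)\psi\|_{H^\ell}\le C_\ell\big(|\psi|_{\ell+1}+\|\eta\|_{W^{\ell+3,\infty}}|\psi|_1\big).
\end{equation}

\subsection{Spatial scaling and the effective equation}
Fix $0<p\le1$ and set
\[
 \delta=\ep^p,\quad \lambda=\ep\delta,\quad \kappa=\max(\ep^3,\lambda^2),\quad
 \gamma=\mathbf 1_{p\ge1/2},\quad \nu=\frac{\sigma^2}{8}\,\mathbf 1_{p\le1/2}.
\]
Thus $\ep^3/\kappa\to\gamma$ and $\sigma^2\lambda^2/8\kappa\to\nu$. The fluid is
at rest for $t\le-1/\ep$, and is set in motion by
\begin{equation}\label{source}
 S=\ep^3S_0(\ep x,\ep t),\qquad P=\ep^2P_0(\ep x,\ep t),\qquad
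 S_0,P_0\in C_c^\infty(\R\times(-1,0)).
\end{equation}
For $t\ge0$ the motion is free. The source emits the two profiles
\[
 f_\pm(Y)=\frac12\int(S_0\mp\partial_1P_0)\big(\pm(Y+\tau),\tau\big)\,d\tau .
\]
Any $f_+\in C_c^\infty$ can be obtained, by taking $P_0=0$ and
$S_0(X,\tau)=2\vartheta(\tau)f_+(X-\tau)$ with $\int\vartheta=1$.

Let $q_\pm$ solve
\begin{equation}\label{eff}
 q_\tau+\gamma\big(\tfrac32qq_Y+\tfrac16q_{YYY}\big)=\nu q_{YY},\qquad q_\pm(0)=f_\pm .
\end{equation}
These solutions exist for all $\tau\ge0$ and are smooth with values in every $H^r$
\cite{BS,MR}. We write $\mathcal K=\nu\partial_Y^2-\frac\gamma6\partial_Y^3$ for
the linear part.

\section{Homogenization and scale separation}

\subsection{Mixing and the effective depth}
The process $\mu$ is stationary. Define
\begin{equation}\label{z}
 \bar\mu=\E\mu,\quad c=\bar\mu^{-1/2},\quad \mu=\bar\mu(1+\delta m),\quad
 z(x)=\frac1c\int_0^x\Big(1+\frac\delta2m\Big)dx' .
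\end{equation}
Let $\mathsf S$ be the spectral measure of $\beta$. Put $R=(\log\ep)^2$, and let
$m^R(x)$ be the conditional expectation of $m(x)$ given $\beta$ on $[x-R,x+R]$.

\begin{Lemma}\label{depth}
Uniformly in $x$ and in the realization,
\[
 m=\frac{D}{\sinh D}\beta+O(\delta^{1/2}),\qquad m-m^R=O(\ep^N)\ \text{ for all }N.
\]
Moreover $\bar\mu=1+\delta^2\int k\coth k\,d\mathsf S(k)+O(\delta^3)$.
\end{Lemma}

\begin{proof}
Let $H=1+C\delta$ exceed the largest depth, and let
$\Theta_1=\frac{\sinh yD}{\sinh HD}\beta$. This function is uniformly $C^{1/2}$ in
$-H\le y\le0$. Hence $\Theta-y-\delta\Theta_1$ is $O(\delta^{3/2})$ on the bottom,
and so everywhere. The gradient estimate at $y=0$ gives the first claim.

If two bottoms agree on $[x-R,x+R]$, compare the difference of their functions
$\Theta$ with $C\cosh\frac{x'-x}2\cos\frac y2/\cosh\frac R2$. Their values of
$\mu(x)$ then differ by $O(e^{-R/2})$, which gives the second claim.

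Finally let $\vartheta=\Theta-y$, which equals $-\delta\beta$ on the bottom.
Green's formula and $\E\beta=0$ give
\[
 \bar\mu=\E\int|\nabla\Theta|^2dy=1+\E\int|\nabla\vartheta|^2dy .
\]
The last term is the minimum over stationary functions with the boundary values of
$\vartheta$. The map $(x,y)\mapsto(x,y-\delta\beta y)$ transfers this problem to
the flat strip and changes the energy by a factor $1+O(\delta)$. In the flat strip
the minimum is $\delta^2\int k\coth k\,d\mathsf S$.
\end{proof}

\subsection{Scale separation}
The basic linear model for the elevation $\eta$ and the discharge $Q$ is
\begin{equation}\label{string}
 \eta_t+Q_x=0,\qquad \mu Q_t+\eta_x=0 .
\end{equation}
Its generator $\cA$ is skew-adjoint for the energy $\int(\eta^2+\mu Q^2)$. Write
the solutions proportional to $e^{-ik\ep t}$ as
\[
 \eta=A_+e^{ik\ep z}+A_-e^{-ik\ep z},\qquad Q=c\,(A_+e^{ik\ep z}-A_-e^{-ik\ep z}).
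\]
Then $A=(A_+,A_-)$ satisfies
\begin{equation}\label{transfer}
 \frac{dA}{dx}=\frac{ik\lambda m}{2c}
 \begin{pmatrix}0&-e^{-2ik\ep z}\\ e^{2ik\ep z}&0\end{pmatrix}A,
\end{equation}
which conserves $|A_+|^2-|A_-|^2$. We use the variable $X=\kappa x\in[-L,L]$. In
\eqref{transfer} we shift $z$ by a constant, so that $\varphi^\ep=\ep(z-x/c)$
vanishes at $X=-L$. Let $M_k^\ep(X)\in SU(1,1)$ be the fundamental matrix with
$M_k^\ep(-L)=I$.

\begin{Lemma}\label{diff}
Let $k_1,\dots,k_n$ have distinct nonzero moduli. Then
$(\varphi^\ep,M^\ep_{k_1},\dots,M^\ep_{k_n})$ converges in law in $C[-L,L]$ to
independent processes. The first is $\sqrt{2\nu}$ times a Brownian motion. The
others solve the Stratonovich equations
\begin{equation}\label{sde}
 dM_k=\sqrt{2\nu}\,k\begin{pmatrix}0&d\overline{W}_k\\ dW_k&0\end{pmatrix}\circ M_k,
\end{equation}
where the $W_k$ are complex Brownian motions with $dW_k\,d\overline W_k=dX$.
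\end{Lemma}

\begin{proof}
We use perturbed test functions and the following criterion
\cite[Theorem 3.9.4 and Section 4.8]{EK}. Suppose the martingale problem for
$\mathcal G$ is well posed, without explosion, and the initial point is fixed.
Suppose that for each $f\in C_c^\infty$ the process
$f(Y^\ep)-\int\mathcal Gf(Y^\ep)\,dX$ differs from a martingale by a process whose
supremum tends to zero in $L^1$. Then $Y^\ep$ converges in law to the solution of
the martingale problem.

First replace $m$ by $m^R$. The vector $Y$ in the statement then solves
\[
 Y'=\lambda\sum_j\zeta_j(x)\mathbf V_j(Y),\qquad \zeta_j=c^{-1}m^Re^{i\omega_jx},
 \qquad\omega_j\in\{0,\pm2k_i\ep/c\},
\]
with fixed smooth complex vector fields $\mathbf V_j$. It is adapted to the
filtration $\mathcal F_x$ generated by $\beta$ on $(-\infty,x+R]$. Mixing gives
\[
 \E\big|\E(\zeta_j(x+y)|\mathcal F_x)\big|\le C\alpha(y-2R).
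\]
Since $y\alpha(y)\to0$, we can choose $\Lambda=o(\kappa^{-1/2})$, with
$\Lambda\ge4R$, such that $\kappa^{-1/2}\alpha(\Lambda/2)\to0$. Set
$\chi_j(x)=\int_0^\Lambda\E(\zeta_j(x+y)|\mathcal F_x)\,dy$. Then
\[
 f(Y)+\lambda\sum_j\chi_j\mathbf V_jf
 -\int^x\Big[\lambda^2\sum_{i,j}\zeta_i\chi_j\mathbf V_i\mathbf V_jf
 +\lambda\sum_j\E(\zeta_j(y+\Lambda)|\mathcal F_y)\mathbf V_jf\Big]dy
\]
is a martingale. The second and the last terms are negligible, by the choice of
$\Lambda$.

Divide the line into windows of length $\ell=\ep^{-1}\delta^{-1/2}$. We claim that
the average of $\zeta_i\chi_j$ over a window tends in $L^1$ to
$\frac{\sigma^2}2\mathbf 1_{\omega_i+\omega_j=0}$, uniformly in the window. The
part $y>4R$ of $\chi_j$ contributes at most $C\int_{2R}^\infty\alpha$. For
$y\le4R$, the variables
\[
 \zeta_i(x)\big[\zeta_j(x+y)-\E(\zeta_j(x+y)|\mathcal F_x)\big]
\]
are orthogonal at distances greater than $4R$. So the conditioning can be removed
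with an error $O(R^{3/2}\ell^{-1/2})$. By mixing, $\zeta_i(x)\zeta_j(x+y)$ can then
be replaced by its mean with the same error. There remains
\[
 \frac1{c^2\ell}\int_{\rm window}e^{i(\omega_i+\omega_j)x}dx\,
 \int_0^{4R}\E\big(m^R(0)m^R(y)\big)e^{i\omega_jy}dy .
\]
The last integral tends to $\sigma^2/2$ by Lemma \ref{depth}, because the kernel
of $D/\sinh D$ has mass one. Since $\ep\ell\to\infty$, the claim follows.

On a window $\mathbf V_i\mathbf V_jf(Y)$ varies by $O(\lambda\ell)=O(\delta^{1/2})$,
while $\E|\chi_j|\le CR$. An incomplete window contributes
$O(\lambda^2\ell\Lambda)=o(1)$. The criterion therefore applies with
$\mathcal G=4\nu\sum_{\omega_i+\omega_j=0}\mathbf V_i\mathbf V_j$. The factors
$e^{\pm2ik\varphi}$ cancel in this sum, and $\mathcal G$ is the generator of the
stated process.

Finally we restore $m$. This changes $\varphi^\ep$ and the coefficients of
\eqref{transfer} by $O(\ep^N)$. The matrices just considered, and their inverses,
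are bounded in probability uniformly in $X$. By variation of constants, $M_k^\ep$
therefore changes by $o(1)$ in probability.
\end{proof}

Independence of the frequencies yields a law of large numbers in $k$.

\begin{Lemma}\label{lln}
Let $\Gamma$ be a bounded continuous map from $C([-L,L];SU(1,1))$ to
$C([-L,L]^2)$, and let $w\in C_c(\R)$. Then, in probability,
\[
 \sup_{Y\in\R}\,\sup_{X_0,X}\Big|\int w(k)e^{ikY}
 \big[\Gamma(M_k^\ep)-\E\Gamma(M_k)\big](X_0,X)\,dk\Big|\to0 .
\]
\end{Lemma}

\begin{proof}
Fix $(X_0,X)$. Call the integral $I(Y)$, and let $\Delta_k$ be the bracket times
$w(k)$. Since $I$ is band limited, $\|I\|_{L^\infty}\le C\|I\|_{L^4}$. By
Plancherel's theorem,
\[
 \E\|I\|_{L^4}^4=2\pi\iiint\E\big(\Delta_{k_1}\Delta_{k_2}
 \overline{\Delta_{k_3}}\,\overline{\Delta_{k_1+k_2-k_3}}\big)\,dk_1dk_2dk_3 .
\]
For almost every triple the four frequencies have distinct nonzero moduli. The
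integrand then tends to zero by Lemma \ref{diff}, and so does the integral.

The modulus of continuity of $\Gamma(M)$ at scale $h$ is a bounded continuous
function of $M$. Its mean at $M_k^\ep$ therefore tends to zero as $\ep\to0$ and
then $h\to0$. Integrating this in $k$ reduces the supremum over $(X_0,X)$ to a
finite grid.
\end{proof}

\subsection{Pulses in random characteristic coordinates}
For a profile $f$ and a pair $Z=(\eta,Q)$, define
\[
 \Psi_y^\pm f=\ep^2f\big(\ep(\pm z(x)-y)\big)\,(1,\pm1),\qquad
 |Z|_*=\ep^{-3/2}\sup_{x_0}\|Z\|_{L^2(x_0,\,x_0+1/\ep)} .
\]
Note that $|Z|_*$ is bounded both by $\ep^{-3/2}\|Z\|$ and by
$\ep^{-2}\|Z\|_{L^\infty}$. The next lemma describes the front and also shows that
the scattered wave is small everywhere.

\begin{Lemma}\label{oda}
For every $T$ and every compact set $\mathcal C\subset L^2(\R)$, in probability,
\[
 \sup_{f\in\mathcal C}\ \sup_{|y|,|t|\le T/\kappa}
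 \big|e^{t\cA}\Psi_y^\pm f-\Psi^\pm_{y+t}e^{\nu\kappa|t|\partial_Y^2}f\big|_*\to0 .
\]
\end{Lemma}

\begin{proof}
By reflection we may take the sign $+$. Both terms are bounded by $C\|f\|$, so it
suffices to treat a single $f$ from a dense set. For compactly supported $f$, the
solution does not reach $|X|=L:=3T$. We may therefore set $m=0$ for $|X|>L$. Having
done so, we approximate again and assume $\hat f\in C_c^\infty$.

Let $A^{(1)}$ and $A^{(2)}$ solve \eqref{transfer} with incoming amplitudes
$(A_+(-L),A_-(L))$ equal to $(1,0)$ and $(0,1)$. Put
\[
 \Phi(X_0,X)=(\Phi_+,\Phi_-)=\sum_{j=1,2}\overline{A_+^{(j)}(X_0)}\,A^{(j)}(X).
\]
This is a continuous function of the path $M^\ep_k$, bounded by a polynomial in its
supremum norm.

\smallskip\noindent{\it The mean of $\Phi$.} We show that for the limit process
\eqref{sde},
\begin{equation}\label{mean}
 \E\Phi(X_0,X)=\big(e^{-\nu k^2|X-X_0|},\,0\big).
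\end{equation}
Let $R_+$ and $R_-$ be the reflection coefficients at $X_0$ of the media to the
right and to the left. Then
\[
 A^{(1)}(X_0)=\frac{T_-\,(1,R_+)}{1-R_+R_-},\qquad
 A^{(2)}(X_0)=\frac{T_+\,(R_-,1)}{1-R_+R_-},\qquad |T_\pm|^2=1-|R_\pm|^2,
\]
so that
\[
 \Phi(X_0,X_0)=\frac{(1-|R_-|^2)(1,R_+)+(1-|R_+|^2)\overline{R_-}\,(R_-,1)}{|1-R_+R_-|^2}.
\]
The increments of \eqref{sde} on disjoint intervals are independent. Their laws are
invariant under conjugation by diagonal unitary matrices, which rotates the
reflection coefficients.

Let $X\ge X_0$. Averaging the last formula over the phase of $R_-$ gives
$(1,R_+)$. Let $\binom{\mathsf a\ \bar{\mathsf b}}{\mathsf b\ \bar{\mathsf a}}$ be
the propagator from $X_0$ to $X$, and $\tilde R$ the reflection coefficient of the
medium to the right of $X$. The propagator sends $(1,R_+)$ to
$(1,\tilde R)/(\bar{\mathsf a}-\bar{\mathsf b}\tilde R)$. Averaging over the phase
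of $\tilde R$ gives $(1/\bar{\mathsf a},0)$. In It\^o form,
\[
 d\bar{\mathsf a}=\nu k^2\bar{\mathsf a}\,dX+\sqrt{2\nu}\,k\,\bar{\mathsf b}\,dW,
 \qquad (dW)^2=0,\qquad|\mathsf a|\ge1 .
\]
Hence $\E(1/\bar{\mathsf a})=e^{-\nu k^2(X-X_0)}$. For $X\le X_0$, average first
over the phase of $R_+$, which gives $(1,\overline{R_-})$. The same computation on
the left then gives $(\E(1/\mathsf a),0)$, where $\mathsf a$ now belongs to the
propagator from $X$ to $X_0$. This proves \eqref{mean}.

\smallskip\noindent{\it An exact solution.} Let $\chi_k\in[0,1]$ be a continuous
function of $\sup_X|M_k^\ep|$, equal to $1$ below $\varrho$ and to $0$ above
$2\varrho$. Choose $x_0$ with $z(x_0)=y$, and put $X_0=\kappa x_0$. Superpose the
two time-harmonic solutions $A^{(j)}$ with the weights
\[
 \frac{\ep^2}{2\pi}\hat f(k)\chi_k\overline{A^{(j)}_+(X_0)}\,e^{-ik\ep z(x_0)}\,dk .
\]
This is an exact solution $Z(t)$ of \eqref{string}. As $t\to-\infty$ it is
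asymptotic in $L^2$ to its two incoming waves. By Plancherel's theorem its energy
is therefore
\[
 \frac{c\,\ep^3}{\pi}\int|\hat f|^2\chi_k^2\,\Phi_+(X_0,X_0)\,dk,
 \qquad\text{where }\Phi_+(X_0,X_0)\ge0 .
\]
Apply Lemma \ref{lln} to $\chi_k\Phi$. Since \eqref{sde} is linear,
$\sup_X|M_k|$ has all moments, locally uniformly in $k$. So the cutoff has a
negligible effect on \eqref{mean} when $\varrho$ is large.

In the rest of the proof, $o(1)$ means small in probability as $\ep\to0$ and then
$\varrho\to\infty$, uniformly in $x$, $y$ and $t$. The energy of $Z$ is at most
$\ep^3(2\|f\|^2+o(1))$, and
\[
 \ep^{-2}Z(t,x)=\big(e^{\nu|X-X_0|\partial_Y^2}f\big)
 \big(\ep(z(x)-z(x_0)-t)\big)(1,1)+o(1).
\]
Here $X$ is frozen at $\pm L$ outside $[-L,L]$. Where the argument of the profile
is at most $\ep^{-1/2}$ in modulus, $|X-X_0|=\kappa|t|+o(1)$. Elsewhere the profile
is $o(1)$. Thus
\[
 \big\|Z(t)-\Psi^+_{y+t}e^{\nu\kappa|t|\partial_Y^2}f\big\|_{L^\infty}=o(\ep^2).
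\]

It remains to compare the data. Let $Z_0=\Psi_y^+f$. It has energy
$\ep^3(2\|f\|^2+o(1))$ and $L^1$ norm $O(\ep)$. In the energy inner product,
\[
 \|Z(0)-Z_0\|^2=\|Z(0)\|^2-\|Z_0\|^2-2\,{\rm Re}\,(Z(0)-Z_0,Z_0)\le o(\ep^3).
\]
Conservation of energy gives $|Z(t)-e^{t\cA}Z_0|_*=o(1)$ for all $t$.
\end{proof}

We now include dispersion. Let $\mathcal W(t)$ be the group of the linear water
wave equations
\begin{equation}\label{lin}
 \eta_t+Q_x=0,\qquad \cQ_0^{-1}Q_t+\eta_x=0 .
\end{equation}
It conserves $\|\eta\|^2+\langle Q,\cQ_0^{-1}Q\rangle\simeq\|\eta\|^2+\|Q\|^2_{H^{1/2}}$.

\begin{Prop}\label{linear}
For every $T$ and every compact set $\mathcal C\subset H^1(\R)$, in probability,
\[
 \sup_{f\in\mathcal C}\ \sup_{|y|\le T/\kappa,\ 0\le t\le T/\kappa}
 \big|\mathcal W(t)\Psi_y^\pm f-\Psi^\pm_{y+t}e^{\kappa t\mathcal K}f\big|_*\to0 .
\]
\end{Prop}

\begin{proof}
Let $Z_0=\Psi^\pm_yf$, so that $\|\cA Z_0\|\le C\ep^{5/2}$. Take an even
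$\chi\in C_c^\infty$ equal to $1$ near $0$, and put
$Z_\varrho=\chi(i\cA/\varrho\ep)Z_0$. In the energy norm of \eqref{lin}, the size
of $Z_0-Z_\varrho$ is at most $C\ep^{3/2}(\varrho^{-1}+\ep^{1/2})$. So it is enough
to study $Z_\varrho$ for fixed $\varrho$, and to let $\varrho\to\infty$ afterwards.

The operator $J=(1-\cA^2/3)^{-1/2}$ acts separately on the two components. Let
$(\eta,Q)=e^{t\cA J}Z_\varrho$ and $\tilde Q=JQ$. From $J^2=1+\frac13\cA^2J^2$ we
get
\[
 \eta_t+\tilde Q_x=0,\qquad \mu\tilde Q_t+\partial_x\big(\eta+\tfrac13\eta_{tt}\big)=0 .
\]
By \eqref{Q0}, the pair $(\eta-K'\eta_{tt},\tilde Q)$ solves \eqref{lin} with the
source $-K'\eta_{ttt}$ in the first equation. By \eqref{near} this source is
$O(\delta\ep^{9/2})$ in $L^2$. Since $t\le T\ep^{-3}$ and
$\cA J=\cA+\cA^3/6+O(\ep^5)$ on the range of the cutoff, we find
\[
 \mathcal W(t)Z_\varrho=e^{t\cA+t\cA^3/6}Z_\varrho+O(\delta\ep^{3/2})\quad\text{in }L^2 .
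\]
By the spectral theorem, the main term equals
\[
 \int h(\varsigma)\,e^{(t+\varsigma/\ep)\cA}Z_0\,d\varsigma,\qquad
 \hat h(k)=\chi(k/\varrho)\,e^{i\ep^3tk^3/6}.
\]
The kernels $h$ are bounded in the Schwartz class. Apply Lemma \ref{oda} under the
integral, and use $\Psi^\pm_{y+\varsigma/\ep}f=\Psi^\pm_y[f(\cdot-\varsigma)]$ and
$\ep^3t=\gamma\kappa t+o(1)$.
\end{proof}

\section{Boussinesq regime}

Fix $T$. From now on, functions are defined for $-1/\ep\le t\le T/\kappa$ and
vanish near the initial time. Only finitely many derivatives will be used, and
\emph{smooth} means that enough of them exist in $L^2$. Set
\[
 [f]_J=\max_{i+j\le J}\ep^{-3/2-j}\sup_t\|\partial_x^i\partial_t^jf\|,\qquad
 \|f\|_J=[f]_J+\ep^{-1}[f_x]_J .
\]
The inequality $\|g\|_{L^\infty}^2\le2\|g\|\|g_x\|$ gives, for $i+j\le J$,
\begin{equation}\label{prod}
 \|\partial_x^i\partial_t^jf\|_{L^\infty}\le C\ep^{2+j}\|f\|_J,\qquad
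 [fg]_J\le C\ep^2\|f\|_J[g]_J .
\end{equation}

\subsection{Change of variables}
The velocity $u=\psi_x$ oscillates with the bottom, but the discharge
$Q=\cQ(\eta)u$ varies slowly. We therefore use $Z=(\eta,Q)$ as the unknown. Define
$F=(F_1,F_2)$ by
\[
 \mathcal N=\tfrac12Q^2+F_1(Z),\qquad u=\cQ(\eta)^{-1}Q=\cQ_0^{-1}Q-\eta Q+F_2(Z).
\]
Then \eqref{ww}, with its second equation differentiated in $x$, reads
\begin{equation}\label{mass}
 \eta_t+Q_x=S,
\end{equation}
\begin{equation}\label{res}
 \mathcal R(Z):=\mathcal M(Z)+P_x+\partial_xF_1(Z)+\partial_tF_2(Z)=0,
\end{equation}
where
$\mathcal M(Z)=\partial_t(\cQ_0^{-1}Q-\eta Q)+\partial_x(\eta+\frac12Q^2)$.
Dropping $F$ gives a Boussinesq system with the exact linear part.

\begin{Lemma}\label{rem}
One has $F(0)=0$. On bounded sets for $\|\cdot\|_{J+3}$,
\[
 [F(Z)-F(Z')]_J\le C\ep^2\delta\,\|Z-Z'\|_{J+3}.
\]
\end{Lemma}

\begin{proof}
By \eqref{shape},
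$d\cQ(0)[\eta]u=\eta u+\cQ_0\partial_x(\eta\,\partial_x\cQ_0u)$. With
$u_0=\cQ_0^{-1}Q$, the quadratic parts of $F_1$ and $F_2$ are therefore
\[
 \tfrac12(u_0+Q)(u_0-Q)-\tfrac12Q_x^2,\qquad
 -(\cQ_0^{-1}-1)(\eta u_0)-\eta(u_0-Q)-\partial_x(\eta Q_x).
\]
By \eqref{near} and $\ep\le\delta$, we have $[u_0-Q]_J\le C\delta\|Q\|_J$. By
\eqref{Q0}, $u_0$ obeys the first bound in \eqref{prod}, with two more derivatives.
So \eqref{near} and \eqref{prod} give the estimate for these terms. The rest of $F$
is analytic and of cubic order, by Lemma \ref{DN}(i). Its Lipschitz constant is
$O((\ep^{3/2})^2)$, and $\ep^3\le\ep^2\delta$.
\end{proof}

\subsection{Stability of the Boussinesq system}

\begin{Lemma}\label{stab}
For every $J$ there is $J'$ with the following property. Let $Z'$ be a smooth
solution of \eqref{mass} with $\|Z'\|_{J'}\le C_0$. Let $\phi,\Phi$ be smooth, and
put
\[
 e=\max_{j\le J'}\ep^{-3/2-j}\int\|\partial_t^j\phi\|\,dt
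 +\ep^{-1}[\phi]_{J'}+\ep^{-2}[\Phi]_{J'} .
\]
If $e$ and $\ep$ are small, depending on $C_0,J,T$, there is a smooth solution $Z$
of \eqref{mass} with
\[
 \mathcal M(Z)=\mathcal M(Z')+\phi+\Phi_x,\qquad \|Z-Z'\|_J\le Ce .
\]
\end{Lemma}

\begin{proof}
Under \eqref{mass},
\begin{equation}\label{M}
 \mathcal M(Z)=(\cQ_0^{-1}-\eta)Q_t+\eta_x+2QQ_x-SQ .
\end{equation}
Since $\cQ_0$ has order $-1$, the system is a semilinear perturbation of
\eqref{lin} in $H^r\times H^{r+1/2}$, $r\ge1$. A smooth solution exists as long as
it stays small in $H^1\times H^{3/2}$. It therefore suffices to prove the estimate.

The difference $(\rho,v)=Z-Z'$ satisfies $\rho_t+v_x=0$ and
\begin{equation}\label{dif}
 (\cQ_0^{-1}-\eta)v_t+\rho_x+2Qv_x=\rho Q'_t+(S-2Q'_x)v+\phi+\Phi_x .
\end{equation}
Let a subscript $j$ denote $\partial_t^j$. Put $I=2J+6$ and
\[
 E^2=\sum_{j\le I}\ep^{-3-2j}\big(\|\rho_j\|^2+\langle v_j,(\cQ_0^{-1}-\eta)v_j\rangle\big).
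\]
We work on an interval where $E\le1$ and $\eta$ is small. Since
$v_{j,x}=-\rho_{j+1}$, we have $\|v_j\|_{L^\infty}\le C\ep^{2+j}E$ for $j\le I-1$.
Also $\|\cQ_0^{-1}v_{j+1}\|\le C(\|v_{j+1}\|+\|\rho_{j+2}\|)$. Solving \eqref{dif}
for $\rho_x$ then gives, for $j\le I-2$,
\[
 \|\rho_{j,x}\|\le C\ep^{5/2+j}(E+e),\qquad \|\rho_j\|_{L^\infty}\le C\ep^{2+j}(E+e).
\]
In particular $\eta_t$ and $Q_x$ are $O(\ep^3)$ in $L^\infty$.

Apply $\partial_t^j$ to \eqref{dif} and multiply by $v_j$. The terms on the left
with the highest derivatives give the derivative of the energy, together with
multiples of $\int\eta_tv_j^2$ and $\int Q_xv_j^2$. In the other products, replace
$v_x$ by $-\rho_t$. Each product then has two factors, carrying $j+1$ time
derivatives in all, and at most $j$ of them fall on any one unknown. One factor
carries at most $I-2$ derivatives and is estimated in $L^\infty$. So each product
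is $O(\ep^{9/2+j}(E+e))$ in $L^2$, as are the terms containing $S$. Finally
\[
 \langle\Phi_{j,x},v_j\rangle=\frac d{dt}\langle\Phi_j,\rho_j\rangle
 -\langle\Phi_{j+1},\rho_j\rangle .
\]
Altogether
\[
 E(t)^2\le C\ep^3\int^tE(E+e)\,dt'+Ce\sup_{t'\le t}E(t'),
\]
and Gronwall's lemma gives $E\le Ce$. This closes the bootstrap.

Each further $x$ derivative is recovered from $v_x=-\rho_t$ and \eqref{dif}, at the
cost of two time derivatives. By induction on $i\ge1$,
$\|\partial_x^i(\rho_j,v_j)\|\le C\ep^{5/2+j}e$ whenever $2i+j\le I$.
\end{proof}

\subsection{Approximate solutions of arbitrary order}
For $t\ge0$ define the two fronts
\[
 Z^{\rm f}(t)=\sum_\pm\Psi_t^\pm q_\pm(\kappa t).
\]

\begin{Prop}\label{approx}
Fix $N$ and $J$. On events of probability tending to one there is a smooth solution
$Z$ of \eqref{mass} with $\|Z\|_J\le C$ and $[\mathcal R(Z)]_J\le\ep^N$. Moreover,
in probability,
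\[
 \ep^{-2}\sup_{t\ge0}\|Z-Z^{\rm f}\|_{L^\infty}\to0 .
\]
\end{Prop}

\begin{proof}
{\it A linear problem.} Let $g_\pm=-\frac32\gamma q_\pm\partial_Yq_\pm$. Let
$\vartheta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.
Put
\[
 \Sigma=-2\kappa\ep^2\vartheta(\ep t)\sum_\pm\pm g_\pm\big(\kappa t,\ep(\pm z-t)\big).
\]
Let $Z^0$ solve \eqref{mass} and $\cQ_0^{-1}Q_t+\eta_x=-P_x-\Sigma$. The energy
estimate for \eqref{lin} applies to all time derivatives. Recovering the $x$
derivatives from the equations, we get $\|Z^0\|_J\le C_J$ for all $J$.

In Duhamel's formula the source is $(S,-\cQ_0(P_x+\Sigma))$. By \eqref{near} we may
replace $\cQ_0$ by $1$, with a relative error $O(\delta)$. With the same error we
may replace $\ep x$ by $\ep z(x)$ in $S$ and $P_x$. At time $t'$, the contribution
of $S$ and $P$ is then
\[
 \frac\ep2\sum_\pm\Psi_0^\pm\big[(S_0\mp\partial_1P_0)(\pm\,\cdot,\ep t')\big].
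\]
By Proposition \ref{linear}, it produces
$\sum_\pm\Psi_t^\pm e^{\kappa t\mathcal K}f_\pm$ for $t\ge0$, up to $o(1)$ in
$|\cdot|_*$. With $\check g(Y)=g(-Y)$, the contribution of $\Sigma$ is
\[
 \kappa\,\vartheta(\ep t')\sum_\pm\big(\Psi^\pm_{t'}g_\pm(\kappa t')
 -\Psi^\mp_{-t'}\check g_\pm(\kappa t')\big).
\]
The first pulse produces
$\Psi_t^\pm\int_0^{\kappa t}e^{(\kappa t-\tau)\mathcal K}g_\pm(\tau)\,d\tau$.
The second evolves into $\Psi^\mp_{t-2t'}$ applied to profiles in a compact subset
of $H^1$. These profiles vanish uniformly at infinity. As $t'$ varies, their
argument moves at speed $2\ep$, and $\ep/\kappa\to\infty$. So the integral of this
term in $t'$ is $o(\ep^2)$ in $L^\infty$.

Duhamel's formula for \eqref{eff} now gives $|Z^0-Z^{\rm f}|_*\to0$, uniformly for
$t\ge0$, in probability. Interpolation with the bounds on derivatives yields
\begin{equation}\label{close}
 \sup_{t\ge0}\|\partial_t^j(Z^0-Z^{\rm f})\|_{L^\infty}=o(\ep^{2+j}),\qquad j=0,1 .
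\end{equation}

\smallskip\noindent{\it The Boussinesq solution.} By \eqref{M},
$\mathcal M(Z^0)=-P_x-\phi$, where
\[
 \phi=\Sigma+\eta^0Q^0_t-2Q^0Q^0_x+SQ^0,\qquad [\phi]_J\le C_J\ep^3 .
\]
We claim that the number $e$ of Lemma \ref{stab}, for this $\phi$ and $\Phi=0$,
tends to zero in probability. If $p<1/2$, this holds because $\ep^3/\kappa\to0$.

If $p\ge1/2$, the times $t\le\ep^{-2}$ contribute $O(\ep)$. For later times
$\phi=\Sigma+\eta^0Q_t^0+2Q^0\eta^0_t$. In each product, estimate one factor in
$L^2$ and the other by \eqref{close}. This allows us to replace $Z^0$ by
$Z^{\rm f}$, with an error $o(\ep^{9/2})$ in $L^2$. Products of the two different
fronts are also $o(\ep^{9/2})$, since the fronts have separated. The
self-interactions equal $-3\ep^5\sum_\pm\pm q_\pm\partial_Yq_\pm$ to leading order,
and they cancel $\Sigma$. So $\|\phi\|=o(\ep^{9/2})$ uniformly for $t\ge\ep^{-2}$.
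Interpolation in $t$ gives $\|\partial_t^j\phi\|=o(\ep^{9/2+j})$, which proves the
claim.

Lemma \ref{stab} now provides $Z^1$ with $\mathcal M(Z^1)=-P_x$. The difference
$Z^1-Z^0$ tends to zero in probability in any prescribed norm $\|\cdot\|_J$.

\smallskip\noindent{\it Corrections.} For $n\ge1$, solve \eqref{mass} together with
\[
 \mathcal M(Z^{n+1})=-P_x-\partial_xF_1(Z^n)-\partial_tF_2(Z^n).
\]
To do so, apply Lemma \ref{stab} with $Z'=Z^n$, $\Phi=-\Delta_1$ and
$\phi=-\partial_t\Delta_2$. Here $\Delta=F(Z^1)$ if $n=1$, and
$\Delta=F(Z^n)-F(Z^{n-1})$ otherwise. By Lemma \ref{rem}, each step gains a factor
$C\delta$ and loses finitely many derivatives. Starting with enough derivatives, we
get $\|Z^{n+1}-Z^n\|_J\le C\delta^n$ and $[\mathcal R(Z^{n+1})]_J\le C\delta^n$.
Take $n>N/p$.
\end{proof}

\section{The KdV regime}

\subsection{The linearized equations and the main theorem}
Write \eqref{ww} as $\cP(U)=0$, with $U=(\eta,\psi)$. For a variation
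$\dot U=(\dot\eta,\dot\psi)$, let $n=\dot\eta$ and $\theta=\dot\psi-B\dot\eta$. By
\eqref{shape}, the equation $d\cP(U)\dot U=(F_\eta,F_\psi)$ is equivalent to
\begin{equation}\label{L}
 n_t=\cT^*n+G\theta+f_1,\qquad \theta_t=-\cT\theta-an+f_2,
\end{equation}
where
\[
 \cT=V\partial_x,\qquad a=1+B_t+VB_x,\qquad f_1=F_\eta,\qquad f_2=F_\psi-BF_\eta .
\]
This holds whether or not $U$ is a solution. We consider states for which, at all
times,
\begin{equation}\label{hyp}
 \|(\eta,V)\|_{W^{6,\infty}}\le C\ep^2,\qquad
 \big\|\big(\eta_t,V_t,a-1,a_t,(V/\mu)_x\big)\big\|_{W^{6,\infty}}\le C\ep^3 .
\end{equation}
Note that $V_x$ itself is only $O(\ep^2\delta)$.

Let $Z=(\eta,Q)$ be given by Proposition \ref{approx}, with $N$ and $J$ large, and
let $u=\cQ(\eta)^{-1}Q$. Define $U_a=(\eta,\psi_a)$ by
\[
 \psi_a=-\int^t\big(\eta+\mathcal N(\eta,u)+P\big)\,dt' .
\]
Then $\partial_t(u-\partial_x\psi_a)=\mathcal R(Z)$. Fix an integer $s\ge20$, and
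set
\[
 \|W\|_{(\ell)}=\max_{j\le2}\sup_t\|\partial_t^jW\|_{H^\ell},\qquad
 [f]_{(\ell)}=\max_{j\le1}\sup_t\|\partial_t^jf\|_{H^\ell}.
\]
In what follows, $J$ is always large compared with $\ell$ and $s$.

\begin{Lemma}\label{coef}
One has $[\cP(U_a)]_{(\ell)}\le\ep^{N-3}$. If $\|W\|_{(2s)}\le\ep^3$, then
$U=U_a+W$ satisfies \eqref{hyp}.
\end{Lemma}

\begin{Lemma}[Wave action]\label{action}
Under \eqref{hyp} there is a time-dependent quadratic form
$E\simeq\|n\|^2_{H^{-1/4}}+|\theta|^2_{1/4}$ such that solutions of \eqref{L}
satisfy
\[
 \frac{dE}{dt}\le C\ep^3E+CE^{1/2}\big(\|f_1\|_{H^{-1/4}}+|f_2|_{1/4}\big).
\]
\end{Lemma}

\begin{Lemma}\label{tame}
For each $\ell\ge0$ there is $c_\ell$, independent of $N$ and $J$, with the
following property. If $\ep$ is small and $\|W\|_{(2s)}\le\ep^3$, the solution from
rest of $d\cP(U_a+W)\dot U=f$ satisfies
\[
 \|\dot U\|_{(\ell)}\le\ep^{-c_\ell}\big([f]_{(\ell+s)}+\|W\|_{(\ell+s)}[f]_{(s)}\big).
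\]
\end{Lemma}

These lemmas are proved in Section \ref{proofs}. They lead to our main result.

\begin{Thm}\label{main}
Assume {\rm(H)}, and let $0<p\le1$, $T>0$ and $s\ge20$. Let the source be given by
\eqref{source}, the profiles $q_\pm$ by \eqref{eff}, and $z$ by \eqref{z}. With
probability tending to one as $\ep\to0$, the water wave equations \eqref{ww} have a
unique solution starting from rest,
\[
 (\eta,\psi)\in C^2\big([-1/\ep,T/\kappa];H^{2s}(\R)\big).
\]
In probability,
\[
 \sup_{0\le t\le T/\kappa}\ \sup_{x\in\R}\Big|\ep^{-2}(\eta,\psi_x)(x,t)
 -\sum_\pm q_\pm\big(\kappa t,\ep(\pm z(x)-t)\big)(1,\pm1)\Big|\to0 .
\]
Moreover, the process $X\mapsto\ep\big(z(X/\kappa)-X/(c\kappa)\big)$ converges in
law, locally uniformly, to $\sqrt{2\nu}\,\mathcal B(X)$, where $\mathcal B$ is a
standard two-sided Brownian motion.
\end{Thm}

\subsection{Solution procedure: proof of the theorem}
We use a Nash--Moser iteration, as was done for water waves in \cite{La}. Let
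$U=U_a+W$. For $W$ and $W+W'$ in the ball $\|\cdot\|_{(2s)}\le\ep^3$, Lemma
\ref{DN}(i) gives
\[
 [d\cP(U)W']_{(s)}\le C\|W'\|_{(2s)},\qquad
 [\cP(U+W')-\cP(U)-d\cP(U)W']_{(s)}\le C\|W'\|_{(2s)}^2 .
\]
From \eqref{tameG}, \eqref{shape} and the usual product estimates we also have
\[
 [\cP(U)]_{(\ell)}\le C(1+\|W\|_{(\ell+s)}).
\]

Fix $\ell=18s+15$, $d=8s+6$ and $A=1+\max(c_0,c_\ell)$. Then choose $N\ge Ad+3$ and
$J$ large. Let $\Lambda_0=\ep^{-A}$ and $\Lambda_{j+1}=\Lambda_j^{3/2}$. Let
$\Pi_j$ be the Fourier projection in $x$ onto $|k|\le\Lambda_j$. Starting from
$W_0=0$, define
\[
 \dot U_j=-d\cP(U_a+W_j)^{-1}\cP(U_a+W_j),\qquad W_{j+1}=W_j+\Pi_j\dot U_j .
\]
Put $e_j=[\cP(U_a+W_j)]_{(s)}$ and $h_j=1+\|W_j\|_{(\ell+2s)}$. We show by
induction that $W_j$ lies in the ball and that
\[
 e_j\le\Lambda_j^{-d},\qquad h_j\le\Lambda_j^{4s+4}.
\]
For $j=0$ this follows from Lemma \ref{coef}. Given the bounds at step $j$, Lemma
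\ref{tame} yields
\[
 \|\dot U_j\|_{(0)}\le\Lambda_je_j,\qquad \|\dot U_j\|_{(\ell)}\le\Lambda_jh_j .
\]
Hence $\|W_{j+1}-W_j\|_{(2s)}\le C\Lambda_j^{-6s-5}$, and the sum of these
increments is less than $\ep^3$. Next,
\[
 h_{j+1}\le\Lambda_j^{2s+2}h_j\le\Lambda_{j+1}^{4s+4},
\]
\[
 e_{j+1}\le C\Lambda_j^{2s-\ell}\|\dot U_j\|_{(\ell)}+C\Lambda_j^{4s}\|\dot U_j\|_{(0)}^2
 \le C\Lambda_j^{-12s-10}\le\Lambda_{j+1}^{-d}.
\]
This closes the induction. So $W_j$ converges to some $W$ with $\cP(U_a+W)=0$ and
$\|W\|_{(2s)}\le\ep^3$.

By \eqref{Q0} and Lemma \ref{rem}, $u=Q+o(\ep^2)$ in $L^\infty$. The approximation
therefore follows from Proposition \ref{approx}. The last assertion of the theorem
is contained in Lemma \ref{diff}.

For uniqueness, let $W'$ be the difference between a second solution and ours.
While it is small, it solves the linearized equations with a source bounded in
$H^1$ by $C\|W'\|_{H^5}^2\le C\|W'\|_{H^{-1/4}}\|W'\|_{H^{11}}$. Lemma
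\ref{action}, the bound \eqref{low} below and Gronwall's lemma give $W'=0$. \qed

\subsection{Proofs of the lemmas}\label{proofs}

\smallskip\noindent{\it Proof of Lemma \ref{coef}.}
The second equation of \eqref{ww} holds exactly with $u$ in place of
$\partial_x\psi_a$, and so does the first. Since
$u-\partial_x\psi_a=\int^t\mathcal R(Z)=O(\ep^{N-3/2})$ in high Sobolev norms, the
bound on the residual follows.

By \eqref{prod}, we have $\eta,Q=O(\ep^2)$ and $\eta_t,Q_t=O(\ep^3)$ in
$W^{r,\infty}$, for any fixed $r$. Then $Q_x=S-\eta_t=O(\ep^3)$ in the same norm.
Up to terms which are $O(\ep^2)$ in $[\cdot]$, hence $O(\ep^{7/2})$ in
$W^{r,\infty}$, we have $B=-Q_x$ and
\[
 V=\mu Q-\partial_xK(\mu^{-1}Q_x).
\]
Thus $V/\mu=Q+O(\ep^3)$, which gives the bound on $(V/\mu)_x$. Each time derivative
gains a factor $\ep$, which gives the other bounds in \eqref{hyp}. Adding $W$
changes all of these quantities by $O(\ep^3)$. \qed

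\medskip\noindent{\it Proof of Lemma \ref{action}.}
Let $b=1/a$ and $L=aG$. The operator $L$ is nonnegative and self-adjoint in
$L^2(b\,dx)$. For $\zeta\ge1$ put
\[
 g=(\zeta+L)^{-1},\qquad \Gamma=ga=(\zeta b+G)^{-1},\qquad \mathsf P=Gg,
\]
\[
 \mathsf R=\zeta g\cT g+\Gamma\cT^*\mathsf P .
\]
The operators $\Gamma$ and $\mathsf P$ are symmetric in $L^2(dx)$. Define
\[
 E=\int_1^\infty\big(\langle\theta,\mathsf P\theta\rangle+\langle n,\Gamma n\rangle
 +2\langle n,\mathsf R\theta\rangle\big)\,\zeta^{-1/2}d\zeta .
\]

\smallskip\noindent{\it Cancellation.} Write $\equiv$ for equality of symmetric
parts. Since $\mathsf Pa=G\Gamma$ and $g=\Gamma b$,
\begin{align*}
 \mathsf Ra&=\zeta\Gamma b\cT\Gamma+\Gamma\cT^*G\Gamma
   \equiv\Gamma(\zeta b+G)\cT\Gamma=\cT\Gamma,\\
 G\mathsf R&=\zeta\mathsf P\cT\Gamma b+G\Gamma\cT^*\mathsf P
   \equiv\mathsf P\cT\Gamma(\zeta b+G)=\mathsf P\cT .
\end{align*}
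Differentiate the integrand of $E$ along \eqref{L}. The terms in which $\cT$ does
not appear cancel, because $\mathsf Pa=G\Gamma$. The terms linear in $\cT$ cancel,
by the two identities above. Apart from the sources, there remains
\begin{equation}\label{left}
 \langle\theta,\mathsf P_t\theta\rangle+\langle n,\Gamma_tn\rangle
 +2\langle n,(\mathbb D\mathsf R)\theta\rangle,
 \qquad \mathbb DA:=A_t+[\cT,A].
\end{equation}

\smallskip\noindent{\it The diagonal terms.} We have $\Gamma=(\zeta b+G)^{-1}$ and
\[
 \langle\theta,\mathsf P\theta\rangle=\min_\phi
 \Big(\int b(\theta-\phi)^2dx+\zeta^{-1}\langle\phi,G\phi\rangle\Big).
\]
So both forms are comparable to those obtained with $b=1$ and
$G=D^2(1+D^2)^{-1/2}$. Also
\[
 \int_1^\infty(\zeta+x)^{-1}\zeta^{-1/2}d\zeta\simeq(1+x)^{-1/2}\qquad(x\ge0).
\]
The first two terms of $E$ are therefore comparable to $|\theta|^2_{1/4}$ and
$\|n\|^2_{H^{-1/4}}$. By \eqref{hyp} and Lemma \ref{DN}(i), we have
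$|b_t|\le C\ep^3b$ and $\pm G_t\le C\ep^3G$. The same two formulas then give
$\pm\mathsf P_t\le C\ep^3\mathsf P$ and $\pm\Gamma_t\le C\ep^3\Gamma$.

\smallskip\noindent{\it The cross term.} Let
$\mathbf R=\int_1^\infty\mathsf R\,\zeta^{-1/2}d\zeta$. To finish the proof it is
enough to show that
\begin{equation}\label{cross}
 \|\mathbf R\theta\|_{H^{1/4}}\le C\ep^2|\theta|_{1/4},\qquad
 \|(\mathbb D\mathbf R)\theta\|_{H^{1/4}}\le C\ep^3|\theta|_{1/4}.
\end{equation}
Indeed the first bound gives the equivalence of norms and controls the sources,
and the second controls \eqref{left}.

With $v=a(Vb)_x$, we have $a\cT^*b=-\cT-v$. Thus
$\mathsf R=g\cT g(\zeta-L)-gvLg$. Now use
\[
 g\cT=\cT g+g[\cT,L]g,\qquad
 \int_1^\infty\frac{\zeta-x}{(\zeta+x)^2}\,\zeta^{-1/2}d\zeta=\frac2{1+x}.
\]
With $g_1=(1+L)^{-1}$, this gives
\begin{equation}\label{Rform}
 \mathbf R=2\cT g_1+\int_1^\infty g\,\mathsf C\,g\,\zeta^{-1/2}d\zeta,\qquad
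 \mathsf C=[\cT,L](2\zeta g-1)-vL .
\end{equation}

The difference $L-G(0)$ has order one with bound $C\ep^2$. Hence
$|\theta|_{r+1}\simeq|\theta|_{1/2}+\|L\theta\|_{H^r}$ for $r=0,\frac14$. By
interpolation, $\|f\|_{H^{1/4}}\simeq\|(1+L)^{1/4}f\|$. Together with the
comparison of forms above, this shows that
\[
 |\theta|_r\simeq\|L^{1/2}(1+L)^{r-1/2}\theta\|,\qquad r=\tfrac14,\ 1,\ \tfrac54 .
\]
The spectral theorem now gives
\[
 |g\theta|_1\le C\zeta^{-1/4}|\theta|_{1/4},\quad
 \|gf\|_{H^{1/4}}\le C\zeta^{-3/4}\|f\|,\quad
 |gf|_1\le C\|f\|,\quad |\zeta g\theta|_1\le C|\theta|_1,
\]
\[
 |g_1\theta|_{5/4}\le C|\theta|_{1/4}\le C\|\theta\|_{H^{1/4}} .
\]
By Lemma \ref{DN} and \eqref{hyp}, the operators $[\cT,L]$, $vL$ and $\mathbb DL$
have order one with bound $C\ep^2$. The operators $\mathbb D[\cT,L]$,
$\mathbb D(vL)$ and $\mathbb D\cT$ have order one with bound $C\ep^3$.

The map $\mathbb D$ is a derivation, and $\mathbb Dg=-g(\mathbb DL)g$. So, as
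operators from $|\cdot|_1$ to $L^2$, we have $\mathsf C=O(\ep^2)$ and
$\mathbb D\mathsf C=O(\ep^3)$. Every term of $g\mathsf Cg$ and of
$\mathbb D(g\mathsf Cg)$ begins and ends with $g$. These two factors supply
$\zeta^{-1/4}\zeta^{-3/4}$, so the integrals converge with the bounds
\eqref{cross}. Finally
\[
 \mathbb D(\cT g_1)=\cT_tg_1-\cT g_1(\mathbb DL)g_1,
\]
and the bounds on $g_1$ give \eqref{cross} for the first term of \eqref{Rform}.
\qed

\medskip\noindent{\it Proof of Lemma \ref{tame}.}
For fixed $\ep$, the system \eqref{L} with $a>0$ is well posed in Sobolev spaces by
the standard energy method \cite{La}. We need only the bounds. For $w=(n,\theta)$
put
\[
 N_r(w)=\sup_t\big(\|n\|_{H^{r-1/4}}+\|\theta\|_{H^{r+1/4}}\big),
\]
and write $f=(f_1,f_2)$. The time interval has length $O(\ep^{-3})$, so Lemma
\ref{action} gives $E^{1/2}\le C\ep^{-3}N_0(f)$. The second equation of \eqref{L}
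gives
\begin{equation}\label{low}
 \|\theta_t\|_{H^{-1}}\le C\big(E^{1/2}+\|f_2\|\big).
\end{equation}
Hence $N_0(w)\le C\ep^{-6}N_0(f)$.

For $\ell\ge1$, apply $\cD^\ell$ to \eqref{L}. The reason for choosing
$\cD=\mu\partial_x$ is that
\[
 [\cD,\cT]=\mu\,(V/\mu)_x\,\cD,
\]
and this coefficient is $O(\ep^3)$. So $\cD^\ell w$ solves \eqref{L} with the source
$\cD^\ell f-\ell\mu(V/\mu)_x\cD^\ell w$, plus other commutators. The term just
displayed only changes the constant in Gronwall's lemma, up to lower order terms.

The other commutators involve ${\rm ad}_{\cD}^iG$, $\cD^ia$ and $\cD^iV_x$ with
$i\ge1$, and ${\rm ad}^i_{\cD}\cT$ with $i\ge2$. All are lower in order by at least
half a derivative. By Lemma \ref{DN}(iii), \eqref{tameG} and interpolation, their
$N_0$ norm is at most
\[
 C\sum_{i=1}^\ell\big(1+\|W\|_{(i+8)}\big)N_{\ell-i+1/2}(w)
 \le C\big(N_{\ell-1/2}(w)+\|W\|_{(\ell+8)}N_{1/2}(w)\big).
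\]
Lemma \ref{action} therefore gives
\[
 N_\ell(w)\le C\ep^{-3}\big(N_\ell(f)+N_{\ell-1/2}(w)+\|W\|_{(\ell+8)}N_{1/2}(w)\big).
\]
Use $N_{\ell-1/2}\le CN_\ell^{1/2}N_{\ell-1}^{1/2}$ to absorb the middle term. For
$\ell=1$ the last term is absorbed in the same way, since $\|W\|_{(9)}\le1$.
Induction on $\ell$ then yields
\[
 N_\ell(w)\le\ep^{-c}\big(N_\ell(f)+\|W\|_{(\ell+8)}N_1(f)\big),
\]
with $c$ depending only on $\ell$. It remains to return to $\dot U$ and to compute
$\dot U_t$ and $\dot U_{tt}$ from the linearized equations. By \eqref{tameG} and
\eqref{shape} these operations are tame, and the total loss is less than $20$
derivatives. \qed

\section{Remarks on the coefficients and on the expectation of solutions}

We first return to the scaling of \cite{dB}. When $p=1$, Theorem \ref{main} shows
that $\ep(z-x/c)\to0$ on the KdV scale. Lemma \ref{depth} gives $c$ up to
$O(\ep^3)$, and we obtain the following.

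\begin{Cor}\label{cor}
Let $p=1$ and $a_*=\frac12\int k\coth k\,d\mathsf S(k)$. Uniformly for $x\in\R$ and
$0\le t\le T\ep^{-3}$, in probability,
\[
 \eta(x,t)=\ep^2\sum_\pm q_\pm\big(\ep^3t,\ \ep(\pm x-(1-\ep^2a_*)t)\big)+o(\ep^2),
\]
where $q_\pm$ solve $q_\tau+\frac32qq_Y+\frac16q_{YYY}=0$.
\end{Cor}

The constant $a_*$ has the form familiar from periodic bottoms \cite{RP,CGNS}. In
our units, the constants of \cite[Theorem 5.7]{dB} are
\[
 b=-\frac7{384}\E(\beta_x^3),\qquad
 a_{KdV}=\int\Big(\frac{k\tanh k}2+\frac14+\frac{k^2}{16}\Big)d\mathsf S(k).
\]
A nonzero $b$ would multiply $\int q^2$ by $e^{2b\tau}$. Corollary \ref{cor} shows
that no such term occurs for the Euler equations, whether or not the statistics are
reversible.

The two speeds also differ. One may read $a_{KdV}$ as the speed correction itself.
One may instead add $\frac14\E\beta^2$ to it, to account for the harmonic mean of
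the oscillating speed used in \cite{dB}. In the first reading, $a_{KdV}$ is close to
$a_*/2$ when the spectrum is concentrated near $k=0$. In the second, it exceeds
$a_*$ by
\[
 \int\Big(\frac12-\frac k{\sinh2k}+\frac{k^2}{16}\Big)d\mathsf S(k),
\]
which is positive for every nonzero bottom. The random delay found in \cite{dB}
agrees with \eqref{z} to first order. For $p=1$ it amounts to $O(\ep^{1/2})$
wavelengths, which is below the accuracy of our theorem.

Now let $p\le1/2$ and $\sigma>0$. For $\tau>0$, in the frame of the mean speed,
\[
 \ep^{-2}\eta\big(c\tau/\kappa+Y/\ep,\ \tau/\kappa\big)\ \longrightarrow\
 q_+\big(\tau,Y+\sqrt{2\nu}\,\mathcal B(\tau)\big)\qquad\text{in law}.
\]
The expectation of the limit is $e^{\nu\tau\partial_Y^2}q_+(\tau)$. The ensemble
average thus undergoes two diffusions with the same coefficient $\sigma^2/8$. One
acts on every realization through \eqref{eff}, and the other comes from the random
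delay.

For nonzero profiles $\int q_\pm^2$ decreases, while the Hamiltonian is conserved.
The missing energy lies in the scattered wave, so the uniform norm in Theorem
\ref{main} cannot be replaced by the energy norm. For the same profiles the KdV
equation fails at $p=1/2$, so the range $p>1/2$ for its validity is sharp.

We have not obtained a rate of convergence, and bottoms of amplitude of order one
are not covered. Nor do we treat Cauchy data which are not adapted to the bottom,
and which radiate free short waves of size $\ep^2\delta$. The stability estimate of
Section 5 loses powers of $\ep$ and does not control perturbations of that size.

\end{document}
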